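\documentclass{llncs}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\IP}{\mathit{IP}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dz}[1]{\|#1\|_{\Z}}
\newcommand{\lar}{\leftarrow}
\newcommand{\n}{\mathbf{not}}
\newcommand{\OAT}{\mathrm{OR}\circ\mathrm{AND}\circ\mathrm{THR}}
\newcommand{\AOT}{\mathrm{AND}\circ\mathrm{OR}\circ\mathrm{THR}}

\begin{document}

\title{Logic programs and clausal theories with\\
weight atoms: an exponential separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study the size of propositional theories with cardinality and weight
atoms that describe the stable models of a logic program. We exhibit
programs of size $O(m)$ for which (1) every such set of clauses without
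new atoms has size $2^{m^{\Omega(1)}}$, and (2) every such system of
pseudo-Boolean constraints has size $2^{m^{\Omega(1)}}$ or uses
$m^{\Omega(1)}$ new atoms. The bounds need no complexity assumption, allow
arbitrary real weights, and persist if the completion of the program is
given for free. They follow from an exponential lower bound for the inner
product function in depth-three circuits that have OR and AND gates above a
layer of arbitrary threshold gates.
\end{abstract}

\section{Introduction}\label{intro}

We ask whether the stable models of a logic program can be described by a
small propositional theory, if that theory may contain {\em cardinality
atoms} and {\em weight atoms}. A monotone cardinality atom $kX$ states that
$k$ or more elements of the set $X$ are true. A weight atom is an arbitrary
linear inequality on truth values. Marek, Niemel\"a and Truszczy\'nski
\cite{mnt04} built a theory of {\em mca-programs}, whose clauses consist of
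monotone cardinality atoms. They asked whether the lemma of Fages
\cite{fag94} extends to such programs, with the aim of computing stable
models by solvers for propositional theories with cardinality atoms.

Liu and Truszczy\'nski \cite{lt06} extended the lemma. They also extended
the loop formulas of Lin and Zhao \cite{lz04}, which deal with programs that
the lemma does not cover. There may be exponentially many loop formulas, and
the known translations of polynomial size, such as that of Janhunen
\cite{jan06}, introduce many new atoms. Lifschitz and Razborov \cite{lr06}
proved that superpolynomial growth is unavoidable without new atoms,
assuming $\mathrm{P}\not\subseteq\mathrm{NC}^1/\mathrm{poly}$. For ordinary
clauses no assumption is needed, because programs can express parity and
small formulas of bounded depth cannot \cite{has86}. That argument fails
once cardinality atoms are allowed. The clauses $\neg(kX)\vee(k+1)X$, for
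odd $k$, already say that an even number of atoms in $X$ are true.

We prove an unconditional exponential lower bound that covers cardinality
atoms and, more generally, weight atoms with any real weights. It holds for
simple programs whose supported models are described by linearly many
ordinary clauses. Thus, the entire cost comes from positive loops. We also
show that a system of pseudo-Boolean constraints for these programs must be
exponentially large unless it has polynomially many new atoms. Here, as is
customary in circuit complexity, ``exponential'' means $2^{m^{\Omega(1)}}$.

The difficulty is that a set of clauses of weight atoms is a circuit of
depth three with threshold gates at the bottom. The classes $\AOT$ and
$\OAT$ of such circuits also arise in the study of polynomial threshold
functions \cite{hp15}. Exponential bounds are known for a single conjunction
of inequalities \cite{jer75,kw15} and for two layers of majority gates
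\cite{hmpst93}. Kane \cite{kan14} bounded the average sensitivity of a
conjunction of inequalities, but that bound says little about conjunctions
that accept a very small fraction of inputs. Tomar \cite{tom26} recently
obtained exponential bounds for threshold gates that feed a linear
combination, a modular gate or a polynomial of low degree. Those bounds also
apply to a function with a short DNF, so these classes do not contain ours.
The bounds of Williams \cite{wil18} and of Murray and Williams \cite{mw18}
cover our circuits and many more, but their hard functions lie in
nondeterministic classes with superpolynomial time bounds. We know of no
earlier superpolynomial lower bound on $\AOT$ or $\OAT$ circuits for a
function in NP. We prove an exponential one for inner product modulo 2.

The proof is a density increment argument in the tradition of Roth
\cite{rot53}, and it borrows several other ideas. We estimate small-ball
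probabilities by the Fourier method, as in Hal\'asz \cite{hal77}. Following
Rudelson and Vershynin \cite{rv08}, we measure the arithmetic structure of
weights by distances to the integer lattice. We remove exceptional
coordinates in the manner of Dunagan and Vempala \cite{dv04}. Finally, we
prove a local limit theorem of the kind used by Kuperberg, Lovett and Peled
\cite{klp17}. We combine these tools to show that the center of a random
perturbation can be kept at a vertex of the Boolean cube through many rounds
of conditioning on linear forms.

\section{Propositional theories with weight atoms}\label{theories}

We identify an interpretation of $n$ atoms with a vector $z\in\{0,1\}^n$. A
{\em weight atom} is an inequality $\ip{\ell}{z}\leq\alpha$, where
$\ell\in\R^n$ and $\alpha\in\R$. Weights may have either sign. Propositional
atoms, monotone cardinality atoms and negations of weight atoms are all
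equivalent to weight atoms.

A {\em clausal theory} is a set of disjunctions of weight atoms. Its {\em
size} is the number of its clauses plus the number of distinct weight atoms
in them. We do not charge for the length of the weights. A {\em
pseudo-Boolean theory} is a clausal theory in which each clause is a single
weight atom.

An $\AOT$ circuit is a conjunction of disjunctions of weight atoms, and an
$\OAT$ circuit is a disjunction of conjunctions of weight atoms. The size of
a circuit is its number of gates. Replacing variables by constants, by other
variables or by their negations does not increase it.

We now define the function used in the main argument. Let $t$ be a positive
integer, $k=t^5$ and $n=2t^{181}$. We divide $[n]=\{1,\ldots,n\}$ into $2k$
{\em blocks} $A_1,B_1,\ldots,A_k,B_k$ of size $t^{176}$. For $z\in\Z^n$, we
set
\[
f(z)=\sum_{i=1}^k\Bigl(\sum_{j\in A_i}z_j\Bigr)
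\Bigl(\sum_{j\in B_i}z_j\Bigr)\bmod 2 .
\]

\begin{theorem}\label{main}
Let $t$ be sufficiently large. Let $K\subseteq\{0,1\}^n$ be the set of
models of a conjunction of at most $2^t$ weight atoms. If $|K|\geq 2^{n-t}$,
then $f$ takes both values on $K$.
\end{theorem}

Let $\IP_m=\sum_{i=1}^m a_ib_i\bmod 2$ be the inner product function of the
variables $a_1,b_1,\ldots,a_m,b_m$.

\begin{corollary}\label{circuits}
For sufficiently large $m$, every $\OAT$ circuit and every $\AOT$ circuit
for $\IP_m$ has size at least $2^{m^{1/360}}$.
\end{corollary}

\begin{proof}
Let $t=\lfloor m^{1/357}\rfloor$. When multiplied out, $f$ is a sum of
$t^{357}\leq m$ products of two variables. Thus, $f$ is obtained from
$\IP_m$ by a substitution. A circuit of size $s$ of either kind then yields
an $\OAT$ circuit of size at most $s$ for $f$ or for $1-f$. Each value of
$f$ is taken on at least a quarter of the cube. Hence, some AND gate accepts
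at least $2^{n-2}/s$ points, and $f$ is constant on them. By Theorem
\ref{main}, $s>2^{t-2}\geq 2^{m^{1/360}}$. \qed
\end{proof}

We prove Theorem \ref{main} in Sections \ref{frames}--\ref{increment}. The
idea is as follows. Suppose that $f$ omits the value $\beta$ on $K$. Take a
vertex $y$ of the cube with $f(y)=\beta$ and perturb it at random. Some
inequality of $K$ fails at $y$. If the perturbation is nearly symmetric in
the direction of that inequality, about half of the perturbations violate it
too. Excluding them almost doubles the density of $K$. We then move the
center to another vertex with value $\beta$, restore the symmetry, and
repeat. After $O(t)$ rounds, the density exceeds 1.

Throughout, $t$ is sufficiently large, and asymptotic notation refers to
$t\to\infty$, uniformly in all other data. Logarithms are binary. We fix
\[
p_0=t^{-92},\qquad \varepsilon=1/(8t),\qquad T=t^{40},\qquad
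N=T/p_0=t^{132}.
\]
A {\em rate} is a number $p\in[p_0/2,p_0]$. Every rate satisfies
\[
pN\geq T/2,\qquad 1/(TN)\leq 2p/T^2,\qquad np^2\leq 2t^{-3}.
\]

We write $\|\theta\|$ for the Euclidean norm and $\theta|_D$ for the
restriction of $\theta$ to a set $D$ of coordinates. We write $[\theta]$ for
the result of rounding each coordinate to a nearest integer, with ties
rounded up, and we set $\dz{\theta}=\|\theta-[\theta]\|$. This is the
distance from $\theta$ to the integer lattice, so it satisfies the triangle
inequality. We put $\ee(\alpha)=\exp(2\pi i\alpha)$ and recall that
\begin{equation}\label{cos}
8\dz{\alpha}^2\leq 1-\cos 2\pi\alpha\leq 2\pi^2\alpha^2 .
\end{equation}

\section{Regular frames}\label{frames}

We record the linear forms on which we have conditioned in a {\em frame}. It
is a pair $(D,U)$, where $D\subseteq[n]$ and $U$ is a subspace of $\R^D$
spanned by integer vectors. The {\em lattice} of the frame is
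$\Lambda=U\cap\Z^D$. By $\det\Lambda$ we mean the volume of its fundamental
domain in $U$, taken to be 1 if $U=\{0\}$. Its square is a positive integer,
so $\det\Lambda\geq1$.

\begin{definition}
A frame $(D,U)$ is {\em flat} if $u_j^2\leq\|u\|^2/(TN)$ for all $u\in U$
and $j\in D$. It is {\em regular} if it is flat and $[\theta]\in U$ for
every $\theta\in U$ such that $\dz{\theta}^2\leq N$.
\end{definition}

To {\em delete} a coordinate is to remove it from $D$ and restrict all
vectors of $U$ accordingly. Let $(D,U)$ be flat, $X\subseteq D$ and
$b\in\Z^{D\setminus X}$. To {\em extend} the frame by $(X,b)$, we delete the
coordinates in $X$ and adjoin $b$ to the subspace. Then, as long as the
frame is not flat, we delete a coordinate at which flatness fails.

Now let $(D,U)$ be regular, $|X|\leq N$ and $\|b\|\leq n^2$. To {\em refine}
the frame by $(X,b)$, we first extend it by $(X,b)$. Then, as long as some
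$\theta$ violates regularity, we extend the current frame by
$(\emptyset,[\theta])$. We call these later extensions {\em repairs}. All
choices are made by some fixed rule. If $(D',U')$ is the result, then
\begin{equation}\label{refine}
D'\subseteq D\setminus X,\qquad U|_{D'}\subseteq U',\qquad b|_{D'}\in U'.
\end{equation}
A frame is {\em admissible} if it is obtained from $([n],\{0\})$ by at most
$2t$ refinements.

\begin{proposition}\label{adm}
In any sequence of at most $2t$ refinements that starts with $([n],\{0\})$,
every refinement terminates. Every admissible frame $(D,U)$ is regular, and:
\begin{enumerate}
\item $\dim U\leq t^2$ and $\det\Lambda\leq 2^{t^2}$.
\item $U$ has a basis of integer vectors of length at most $2^{t^3}$.
\item $D$ contains at least half of every block.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Minkowski's second theorem \cite{cas59}: a lattice of rank $e$ and
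determinant $\Delta$ contains $e$ linearly independent vectors the product
of whose lengths is at most $e^{e/2}\Delta$.

Consider the first $t^2$ extensions, or all of them if there are fewer.
During them, the dimension is at most $t^2$. A nonzero vector in the lattice
of a flat frame has squared length at least $TN$. Thus, each sublattice of
rank $e$ has determinant at least $(TN/e)^{e/2}\geq(4\sqrt N)^e$. In
particular, the quantity
\[
\Psi=\log\det\Lambda-\dim U\cdot\log(2\sqrt N)
\]
is non-negative after each extension. Initially, $\Psi=0$.

Suppose that an extension by $(X,b)$ leads from $(D,U)$ to $(D',U')$. Let
$\Lambda_0$ and $\Lambda_1$ be the kernel and the image of the restriction
map $\Lambda\to\Z^{D'}$, and let $e$ be the rank of $\Lambda_0$. Restriction
does not increase lengths, and it factors through the orthogonal projection
along the span of $\Lambda_0$. Hence,
\[
\det\Lambda_1\leq\det\Lambda/\det\Lambda_0\leq(4\sqrt N)^{-e}\det\Lambda .
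\]
The new lattice $\Lambda'$ contains $\Lambda_1$ and $b|_{D'}$, and these
span $U'$. Let $\rho$ be the distance from $b|_{D'}$ to $U|_{D'}$. We obtain
\begin{equation}\label{psi}
\Psi'\leq\Psi-e+\log\frac{\rho}{2\sqrt N}\quad\mbox{if }\rho>0,
\qquad\quad \Psi'\leq\Psi-e\quad\mbox{if }\rho=0 .
\end{equation}
So, the first extension of a refinement increases $\Psi$ by at most
$2\log n$.

We claim that each repair decreases $\Psi$ by at least 1. In a repair,
$b=[\theta]\notin U$ and $\rho\leq\sqrt N$. The claim follows from
(\ref{psi}) unless $e=0$ and $\rho=0$. In that case the dimension is
unchanged. If $b|_{D'}\notin\Lambda_1$, then $\Lambda_1$ has index at least
2 in $\Lambda'$, and the claim holds. Otherwise, $b|_{D'}=z|_{D'}$ for some
$z\in\Lambda$. Since $z\neq[\theta]$, the vector $u=\theta-z\in U$ has a
coordinate of absolute value at least $1/2$. By flatness, $\|u\|^2\geq
TN/4$, whereas $\|u|_{D'}\|^2\leq N$. Thus, the restriction map on $U$ has a
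singular value at most $1/2$, and none above 1. It follows that
$\det\Lambda'\leq\det\Lambda_1\leq\frac12\det\Lambda$, which proves the
claim.

Consequently, there are at most $2t(1+2\log n)<t^2$ extensions in all. This
gives termination, regularity and the bound on the dimension.

Next, we follow the determinant through the individual operations. Adjoining
a vector multiplies it by at most $n^2$, and all these factors together
amount to at most $2^{t^2}$. Suppose that we delete a coordinate $j$. Let
$\lambda$ be the squared length of the projection of the $j$th unit vector
on the current subspace. Equivalently, $\lambda$ is the maximum of $u_j^2$
over the vectors $u$ of that subspace with $\|u\|\leq1$. If $\lambda=1$, the
unit vector belongs to the lattice. The determinant is then unchanged and
the dimension drops, which happens at most $t^2$ times. If $\lambda<1$,
restriction is injective and multiplies volumes by $\sqrt{1-\lambda}$. The
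determinant is multiplied by at most that factor.

No deletion increases the determinant, so (1) holds. A deletion that is
caused by a failure of flatness has $\lambda>1/(TN)$. As the determinant
remains at least 1, there are at most $t^2+2t^2TN$ such deletions. The sets
$X$ contribute at most $2tN$ more. The total is at most $3t^{174}$, which
gives (3). Finally, nonzero integer vectors have length at least 1. So, the
vectors provided by Minkowski's theorem have length at most
$t^{t^2}2^{t^2}\leq2^{t^3}$, which gives (2). \qed
\end{proof}

For a frame $(D,U)$, we write $\Pi$ for the orthogonal projection on $U$. We
apply it also to vectors in $\R^n$, after restricting them to $D$. Integrals
with respect to $d\theta$ are taken over the torus $U/\Lambda$, with its
Haar probability measure. For $w\in\Z^D$, orthogonality of characters gives
\begin{equation}\label{inv}
\int\ee(\ip{\theta}{w})\,d\theta=
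\begin{cases}1&\mbox{if }w\perp U,\\ 0&\mbox{otherwise.}\end{cases}
\end{equation}
If the frame is flat, a ball in $U$ of radius less than
$\sqrt{TN}/2=t^{86}/2$ embeds in the torus. On such a ball, $d\theta$ is the
Lebesgue measure divided by $\det\Lambda$.

\section{Weight atoms and random moves}\label{moves}

Fix an admissible frame $(D,U)$ and a rate $p$. A {\em random move} is a
vector $V\in\Nat^D$ whose coordinates are independent Poisson variables with
mean $p$. We extend it by zeros outside $D$, and we think of $V_j$ as a
number of {\em tokens} placed at $j$. For $\sigma\in\{-1,1\}^n$, we write
$\sigma V$ for the coordinatewise product.

We will compare $\sigma V$ with the {\em symmetric move} $W$, in which $W_j$
is a sum of $V_j$ independent uniform signs. For $\theta\in\R^D$, put
$\psi(\theta)=\sum_j(1-\cos2\pi\theta_j)$. Then
\begin{equation}\label{char}
\Ex\,\ee(\ip{\theta}{W})=\exp(-p\psi(\theta))
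=|\Ex\,\ee(\ip{\theta}{\sigma V})| .
\end{equation}
Let $q=\Pr[W\perp U]$. By (\ref{inv}),
\begin{equation}\label{q}
q=\int\exp(-p\psi(\theta))\,d\theta\ \geq\ 2^{-t^2-1}.
\end{equation}
For the inequality, we integrate over a unit cube in $U$ centered at 0, on
which $p\psi(\theta)=o(1)$, and use Proposition \ref{adm}(1).

Conditioning on the exact value of a real linear form might reveal the whole
move. The next result replaces the form by one that has small integer
weights, up to scaling, outside a small set of coordinates. The new form
still excludes almost half of the moves orthogonal to $U$.

\begin{proposition}\label{cut}
For every $\ell\in\R^D$ there are $X\subseteq D$, $b\in\Z^{D\setminus X}$,
$g\in\R^D$ and $h\in\R$ such that $|X|\leq N$, $\|b\|\leq n^2$,
$g|_{D\setminus X}=b/n$, and the set
\[
G=\{w\in\Z^D\colon w\perp U,\ \ip{g}{w}<h\}
\]
has the following properties:
\begin{enumerate}
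\item If $w\in\{-1,0,1\}^D$, $w\perp U$ and $\ip{\ell}{w}<0$, then $w\in G$.
\item $\Pr[W\in G]\leq0.51q$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\gamma\geq0$, let
\[
H(\gamma)=\min_{X\subseteq D,\ u\in U}
\bigl(|X|/4+\|(\gamma\ell-u)|_{D\setminus X}\|^2\bigr).
\]
This is the minimum of finitely many functions of the form
$|X|/4+\gamma^2\rho_X^2$. So, $H$ is continuous, and $H(0)=0$.

Suppose that $H(\gamma)<N/4$ for all $\gamma$. Then $\rho_X=0$ for some $X$
with $|X|<N$. That is, for some $u\in U$, the vector $g=\ell-u$ vanishes
outside $X$. We take $b=0$ and $h=0$. Property (1) is immediate, and (2)
holds because $W$ and $-W$ have the same distribution.

Otherwise, we choose $\gamma>0$ with $H(\gamma)=N/4$. We take a minimizing
pair $X,u$ and put $r=\gamma\ell-u$. By minimality, $|r_j|\geq1/2$ on $X$,
$|r_j|\leq1/2$ outside $X$, and $r|_{D\setminus X}$ is orthogonal to
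$U|_{D\setminus X}$. Moreover,
\begin{equation}\label{scale}
|X|/4+\|r|_{D\setminus X}\|^2=N/4 .
\end{equation}
Let $b=[nr|_{D\setminus X}]$. Let $g$ agree with $r$ on $X$ and with $b/n$
elsewhere, and let $h=1/2$. The bounds on $X$ and $b$ hold. Each coordinate
of $g-r$ has absolute value at most $1/(2n)$. For $w$ as in (1), we
therefore have $\ip{g}{w}\leq\gamma\ip{\ell}{w}+1/2<h$.

By symmetry, (2) will follow once we show that
\begin{equation}\label{small}
\Pr[W\perp U,\ |\ip{g}{W}|\leq1/2]=o(q).
\end{equation}
Let $\tau$ be the difference of two independent uniform variables on
$[0,1/2]$. The function
$\Ex\,\ee(\tau\alpha)=(\sin(\pi\alpha/2)/(\pi\alpha/2))^2$ is non-negative,
and it is at least $4/5$ for $|\alpha|\leq1/2$. By (\ref{inv}) and
(\ref{char}), the probability in (\ref{small}) is at most
$\frac54\Ex\,F(\tau)$, where
\[
F(\tau)=\Ex_W\bigl[\mathbf{1}_{W\perp U}\,\ee(\tau\ip{g}{W})\bigr]
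=\int\exp(-p\psi(\theta+\tau g))\,d\theta .
\]
Clearly, $0\leq F(\tau)\leq q$.

Call $\tau$ {\em good} if $|\tau|\geq1/t$ and $\dz{\tau r_j}\geq1/t$ for at
least half of all $j\in X$. The density of $\tau$ is at most 2 and is
supported on $[-1/2,1/2]$. Since $|r_j|\geq1/2$ on $X$, we have
$\Pr[\dz{\tau r_j}<1/t]=O(1/t)$ for each $j\in X$. By Markov's inequality,
$\tau$ is good with probability $1-O(1/t)$.

We claim that for good $\tau$ and every $\theta\in U$,
\begin{equation}\label{far}
\dz{\theta+\tau r}^2\geq N/(8t^2).
\end{equation}
We may assume that $\dz{\theta+\tau r}\leq\sqrt N/2$. By (\ref{scale}),
$\dz{\tau r}\leq\sqrt N/2$, and so $\dz{\theta}^2\leq N$. By regularity,
$v=\theta-[\theta]$ belongs to $U$. By flatness, $|v_j|\leq T^{-1/2}\leq
1/(2t)$ for all $j$. Outside $X$ we have $|v_j+\tau r_j|\leq1/2$. Hence,
these coordinates contribute
\[
\|(v+\tau r)|_{D\setminus X}\|^2\geq\tau^2\|r|_{D\setminus X}\|^2
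\geq\|r|_{D\setminus X}\|^2/t^2
\]
to the left side of (\ref{far}). At least half of the coordinates in $X$
contribute $1/(4t^2)$ or more each. Now (\ref{far}) follows from
(\ref{scale}).

Since $\|g-r\|\leq1$, we get $\dz{\theta+\tau g}^2\geq N/(16t^2)$. By
(\ref{cos}) and (\ref{q}), every good $\tau$ satisfies
$F(\tau)\leq\exp(-T/(4t^2))=o(q)$. This proves (\ref{small}). \qed
\end{proof}

At a vertex of the cube, each coordinate can move in one direction only.
Nevertheless, for most vertices, these one-sided moves behave like symmetric
ones with respect to any event fixed in advance.

\begin{proposition}\label{signs}
Let $G\subseteq\{w\in\Z^D\colon w\perp U\}$. For all but a fraction
$\exp(-\Omega(t^3))$ of the vectors $\sigma\in\{-1,1\}^n$,
\[
|\Pr[\sigma V\in G]-\Pr[W\in G]|\leq q/100
\qquad\mbox{and}\qquad\|\Pi\sigma\|\leq t^{46}.
\]
\end{proposition}

\begin{proof}
We use McDiarmid's inequality \cite{blm13}. If changing the $j$th of several
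independent variables changes a function by at most $c_j$, then the function
differs from its mean by $a$ or more with probability at most
$2\exp(-2a^2/\sum_jc_j^2)$.

Consider a random vector with independent coordinates, the $j$th of which is
distributed as $V_j$, $-V_j$ or $W_j$. If we fix the value of one
coordinate, then by (\ref{inv}) and (\ref{char}) the vector is orthogonal to
$U$ with probability at most $\exp(2p)q\leq2q$. Hence, changing the
distribution of one coordinate by $\alpha$ in total variation changes the
probability of $G$ by at most $2q\alpha$.

For a uniform sign $\sigma_j$, the distributions of $\sigma_jV_j$ and $W_j$
differ by at most $\Pr[V_j\geq2]\leq p^2$. Replacing the coordinates one at
a time, we see that the mean of $\Pr[\sigma V\in G]$ over $\sigma$ differs
from $\Pr[W\in G]$ by at most $2np^2q=o(q)$. Changing one sign changes
$\Pr[\sigma V\in G]$ by at most $2pq$. As $np^2\leq2t^{-3}$, McDiarmid's
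inequality with $a=q/200$ gives the first assertion.

For a unit vector $u$, the same inequality gives
$\Pr[|\ip{u}{\sigma}|\geq t^{45}]\leq2\exp(-t^{90}/2)$. Applying this to an
orthonormal basis of $U$, we get the second assertion. \qed
\end{proof}

\section{Moving the center}\label{center}

Conditioning on $\Pi(\sigma V)=c$ destroys the symmetry if $c\neq0$. We
restore it by splitting off a small part $S$ of the move that accounts for
all of $c$, and adding that part to the center. The density of $K$ is almost
preserved, and we can prescribe the value of $f$ at the new center.

\begin{proposition}\label{recenter}
Let $(D,U)$ be admissible, let $V$ be a random move of rate $p$, and let
$\sigma\in\{-1,1\}^n$ satisfy $\|\Pi\sigma\|\leq t^{46}$. Let $y\in\Z^n$,
$K\subseteq\Z^n$ and $c\in U$ be such that
\[
\Pr[\Pi(\sigma V)=c]\geq2^{-t^6},\qquad
\delta:=\Pr[y+\sigma V\in K\mid\Pi(\sigma V)=c]\geq2^{-t-2}.
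\]
Then for each $\beta\in\{0,1\}$ there is $S\in\Nat^D$ such that
$f(y+\sigma S)=\beta$ and
\[
\Pr[y+\sigma S+\sigma V'\in K\mid\sigma V'\perp U]\geq0.9\,\delta ,
\]
where $V'$ is a random move on $D$ with mean $(1-\varepsilon)p$ in each
coordinate.
\end{proposition}

\begin{proof}
Put each token of $V$ in $S$ independently with probability $\varepsilon$,
and let $V'=V-S$. Then $S$ and $V'$ are independent Poisson vectors, with
means $\varepsilon p$ and $(1-\varepsilon)p$ in each coordinate. Let $C$ be
the event $\Pi(\sigma V)=c$. For $V\in C$, define
\[
\nu(V)=\Pr[\Pi(\sigma S)=c,\ f(y+\sigma S)=\beta\mid V].
\]
We will show that $\nu$ is almost constant on almost all of $C$.

\smallskip\noindent
{\em Step 1: the size of $c$.} Bernstein's inequality \cite{blm13} states
that for $v\in\R^D$,
\[
\Pr\Bigl[\Bigl|\sum_jv_j(V_j-p)\Bigr|\geq a\Bigr]\leq
2\exp\Bigl(-\frac{a^2}{2(p\|v\|^2+a\|v\|_\infty/3)}\Bigr).
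\]
Fix an orthonormal basis of $U$. By flatness, each of its members $u$ has
$\|u\|_\infty^2\leq2p/T^2$. Take $v=\sigma u$ and $a=t^4\sqrt p$. We find
that $\Pi(\sigma V)$ is within $t^5\sqrt p$ of its mean $p\Pi\sigma$, except
with probability at most $2t^2\exp(-t^8/3)<\Pr[C]$. The mean has length at
most $\sqrt p$. Thus, $\|c\|\leq t^6\sqrt p$. Setting
$\zeta=c/(\varepsilon p)$ and $s=\varepsilon(1-\varepsilon)p$, we have
\begin{equation}\label{zeta}
\sqrt p\,\|\zeta\|\leq8t^7,\qquad s\|\zeta\|^2/2\leq4t^{13}.
\end{equation}

\smallskip\noindent
{\em Step 2: typical moves.} Let
$Q_V(\theta)=\exp(-2\varepsilon\sum_jV_j\dz{\theta_j}^2)$. We call $V$ {\em
typical} if
\begin{enumerate}
\item[(a)] $|\sum_jV_ju_ju'_j-p\ip{u}{u'}|\leq t^{-18}p\|u\|\|u'\|$ for all
$u,u'\in U$,
\item[(b)] the integral of $Q_V$ over the set where $\dz{\theta}^2>N$ is at
most $\exp(-\varepsilon T/4)$, and
\item[(c)] $V$ has a token in every block.
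\end{enumerate}
For basis vectors $u,u'$, apply Bernstein's inequality with $v_j=u_ju'_j$
and $a=p/\sqrt T$. Both $\|v\|^2$ and $\|v\|_\infty$ are at most $2p/T^2$,
so the bound is at most $2\exp(-T/5)$. Since $\dim U\leq t^2$, condition (a)
fails with probability at most $2t^4\exp(-T/5)$. If $\dz{\theta}^2>N$, then
\[
\Ex\,Q_V(\theta)=\exp\Bigl(-p\sum_j
\bigl(1-\exp(-2\varepsilon\dz{\theta_j}^2)\bigr)\Bigr)
\leq\exp(-\varepsilon pN)\leq\exp(-\varepsilon T/2).
\]
By Markov's inequality, (b) fails with probability at most
$\exp(-\varepsilon T/4)$. By Proposition \ref{adm}(3), condition (c) fails
with probability at most $2k\exp(-t^{84}/4)$. Altogether, $V$ is atypical
with probability at most $\exp(-t^{14})$.

\smallskip\noindent
{\em Step 3: a local limit estimate.} Fix a typical $V\in C$. For $\omega$
in the complexification of $U$, with $\ip{\cdot}{\cdot}$ extended
bilinearly, let
\[
\Phi(\omega)=\Ex[\exp\ip{\omega}{\sigma(S-V)}\mid V]
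=\exp(-\ip{\omega}{c})\prod_j
\bigl(1-\varepsilon+\varepsilon\exp(\sigma_j\omega_j)\bigr)^{V_j}.
\]
If $\sigma(S-V)\perp U$, then $\ip{\zeta}{\sigma(S-V)}=0$. So, by
(\ref{inv}),
\begin{equation}\label{integral}
\Pr[\Pi(\sigma S)=c\mid V]=\int\Phi(\zeta+2\pi i\theta)\,d\theta .
\end{equation}

Let $B$ be the ball $\|\theta\|\leq t^8/\sqrt p$ in $U$. It embeds in the
torus. For $\theta\in B$ and $\omega=\zeta+2\pi i\theta$, we have
$p\|\omega\|^2=O(t^{16})$ by (\ref{zeta}), and $\|\omega\|_\infty=O(t^8/T)$
by flatness. By (a), $\sum_jV_j|\omega_j|^3=O(t^{24}/T)$. Taylor expansion,
(a) and the identity $(1-\varepsilon)c=s\zeta$ now give
\begin{align*}
\ln\Phi(\omega)&=-(1-\varepsilon)\ip{\omega}{c}
+\frac{\varepsilon(1-\varepsilon)}2\sum_jV_j\omega_j^2
+O\Bigl(\sum_jV_j|\omega_j|^3\Bigr)\\
&=-s\ip{\omega}{\zeta}+\frac s2\ip{\omega}{\omega}+O(t^{-2})\\
&=-\frac s2\|\zeta\|^2-2\pi^2s\|\theta\|^2+O(t^{-2}).
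\end{align*}
Hence, $B$ contributes $(1+o(1))ZJ$ to (\ref{integral}), where
\[
Z=\exp(-s\|\zeta\|^2/2),\qquad J=\int_B\exp(-2\pi^2s\|\theta\|^2)\,d\theta .
\]
Neither $Z$ nor $J$ depends on $V$. As in (\ref{q}), $J\geq2^{-t^2-1}$.
Taking $\theta=0$, we also get $\Phi(\zeta)=(1+o(1))Z$.

For the rest of the torus, we reweight the distribution of $S$ by the factor
$\exp\ip{\zeta}{\sigma(S-V)}/\Phi(\zeta)$. We denote the resulting
expectation by $\Ex^*$. Tokens still enter $S$ independently. Since
$\|\zeta\|_\infty=o(1)$, each does so with some probability
$\eta\in[\varepsilon/2,2\varepsilon]$. For such $\eta$, (\ref{cos}) gives
\[
|1-\eta+\eta\,\ee(\alpha)|^2=1-2\eta(1-\eta)(1-\cos2\pi\alpha)
\leq\exp(-4\varepsilon\dz{\alpha}^2).
\]
Therefore, $|\Phi(\zeta+2\pi i\theta)|\leq\Phi(\zeta)Q_V(\theta)$.

Condition (b) covers the points with $\dz{\theta}^2>N$. By regularity, any
other point of the torus outside $B$ is represented by the vector
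$u=\theta-[\theta]\in U$. This vector has $\|u\|_\infty\leq1/2$ and
$p\|u\|^2>t^{16}$. By (a), $Q_V(\theta)\leq\exp(-\varepsilon t^{16})$ at
such a point. Both contributions are $o(ZJ)$, and so
\begin{equation}\label{local}
\Pr[\Pi(\sigma S)=c\mid V]=(1+o(1))ZJ .
\end{equation}

\smallskip\noindent
{\em Step 4: the value of $f$.} For the same $V$, we have, as in
(\ref{integral}),
\begin{multline}\label{signed}
\Ex\bigl[(-1)^{f(y+\sigma S)}\,\mathbf{1}_{\Pi(\sigma S)=c}\mid V\bigr]\\
=\Phi(\zeta)\int\Ex^*\bigl[(-1)^{f(y+\sigma S)}\,
\ee(\ip{\theta}{\sigma(S-V)})\bigr]\,d\theta .
\end{multline}
Using (c), choose one token in every block, and fix the outcomes of all
other tokens. Up to a factor of modulus 1, the inner expectation becomes a
product of $k$ terms, one for each pair $A_i,B_i$. Each term has the form
$\Ex^*[(-1)^{\xi\xi'}z_\xi z'_{\xi'}]$. Here the bits $\xi$ and $\xi'$ are
the parities of the two blocks, and $z_0,z_1,z'_0,z'_1$ are complex numbers
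of modulus 1.

Each of the four outcomes of $(\xi,\xi')$ has probability at least
$\varepsilon^2/4$. The sum of the four corresponding values has modulus at
most $|z'_0+z'_1|+|z'_0-z'_1|\leq2\sqrt2$. Thus, the term has modulus at
most
\[
1-\varepsilon^2+2\sqrt2\,\varepsilon^2/4\leq1-\varepsilon^2/4 .
\]
It follows that (\ref{signed}) has modulus at most
$\Phi(\zeta)\exp(-t^3/256)=o(ZJ)$. Together with (\ref{local}), this shows
that for every typical $V\in C$,
\[
\nu(V)=(1+o(1))\nu_0,\qquad\mbox{where}\quad\nu_0=ZJ/2\geq\exp(-5t^{13}).
\]

\smallskip\noindent
{\em Step 5: averaging.} We have $0\leq\nu\leq1$, and the probability of an
atypical move is $o(\nu_0\delta\Pr[C])$. Hence,
\[
\frac{\Ex[\mathbf{1}_C\,\mathbf{1}_{y+\sigma V\in K}\,\nu(V)]}
{\Ex[\mathbf{1}_C\,\nu(V)]}=(1+o(1))\delta .
\]
The left side is the probability that $y+\sigma S+\sigma V'\in K$, given
that
\[
\Pi(\sigma S)=c,\qquad f(y+\sigma S)=\beta,\qquad\sigma V'\perp U .
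\]
As $S$ and $V'$ are independent, some value of $S$ has the required
properties. \qed
\end{proof}

\section{Dense sets of models}\label{increment}

We can now prove Theorem \ref{main}. Let $L$ be the set of vectors $\ell$ in
the inequalities $\ip{\ell}{z}\leq\alpha$ that define $K$. Suppose that $f$
does not take the value $\beta$ on $K$.

We first list all frames that the argument may need. A {\em history} is a
sequence of at most $2t$ elements of $L$. To a history of length $i$ we
assign the rate $(1-\varepsilon)^{i+1}p_0\geq p_0/2$ and an admissible
frame. The empty history has the frame $([n],\{0\})$. Suppose that a history
of length less than $2t$ has the frame $(D,U)$, and let $\ell\in L$.
Proposition \ref{cut}, applied to $\ell|_D$, provides $X$, $b$, $g$, $h$ and
$G$. We fix one such choice. The history extended by $\ell$ receives the
refinement of $(D,U)$ by $(X,b)$.

Next, we choose a starting vertex $x\in\{0,1\}^n$ and put $\sigma_j=1-2x_j$.
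There are at most $2^{2t^2+1}$ histories, and the objects just defined do
not depend on $x$. We apply Proposition \ref{signs} to the frame and the
rate of every history, both with the set $\{w\in\Z^D\colon w\perp U\}$ and
with each set $G$ fixed above for that history. All its conclusions hold
simultaneously, except for a fraction $\exp(-\Omega(t^3))$ of the vertices
$x$.

Let $V$ be a random move of rate $p_0$ on $[n]$. With probability at least
$1-np_0^2$, no coordinate of $V$ exceeds 1. For every such $V$, if $x$ is
uniform on the cube then so is $x+\sigma V$. Thus, the mean over $x$ of
$\Pr[x+\sigma V\in K]$ is at least $(1-o(1))2^{-t}$. It follows that
\begin{equation}\label{start}
\Pr[x+\sigma V\in K]\geq2^{-t-1}
\end{equation}
for at least a fraction $2^{-t-2}$ of the vertices. We fix a vertex $x$ that
satisfies (\ref{start}) and all the conclusions of the previous paragraph.

\begin{proposition}\label{induction}
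For every $i=0,\ldots,2t$ there are a history of length $i$ and a point
$y\in x+\sigma\Nat^n$ such that $f(y)=\beta$ and
\[
\Pr[y+\sigma V\in K\mid\sigma V\perp U]\geq1.6^i\cdot2^{-t-2}.
\]
Here $(D,U)$ is the frame of the history, and $V$ is a random move on $D$
with the rate of the history.
\end{proposition}

\begin{proof}
For $i=0$, we apply Proposition \ref{recenter} to (\ref{start}), with the
frame $([n],\{0\})$ and $c=0$.

Assume the assertion for some $i<2t$, and let $\delta$ be the conditional
probability in it. For $v\in\Nat^n$, the point $x+\sigma v$ is a vertex of
the cube exactly when no coordinate of $v$ exceeds 1. Since $\delta>0$, some
point $y+\sigma V$ is a vertex, and hence so is $y$. As $f(y)=\beta$, we
have $y\notin K$. Thus, there is $\ell\in L$ such that
$\ip{\ell}{z}<\ip{\ell}{y}$ for all $z\in K$.

Let $X,b,g,h,G$ be the objects fixed for $\ell$, and let $(D',U')$ be the
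frame of the extended history. If $y+\sigma V\in K$ and $\sigma V\perp U$,
then $\sigma V\in G$ by Proposition \ref{cut}(1). By Proposition
\ref{cut}(2) and the choice of $x$,
\begin{equation}\label{gain}
\Pr[\sigma V\in G,\ y+\sigma V\in K]\geq0.99\,\delta q,\qquad
\Pr[\sigma V\in G]\leq0.52\,q .
\end{equation}

Write $V=V^0+V^1$, where $V^0$ is supported on $D\setminus D'$ and $V^1$ on
$D'$. These two vectors are independent. Let $\Pi'$ be the projection on
$U'$. We partition the moves into {\em cells} according to the values of
$V^0$ and $c=\Pi'(\sigma V^1)$. By (\ref{refine}), the cell determines
$\ip{g}{\sigma V}$, as well as $\ip{u}{\sigma V}$ for every $u\in U$. Hence,
the event $\sigma V\in G$ is a union of cells.

Call a value $c$ {\em rare} if $\Pr[\Pi'(\sigma V^1)=c]<2^{-t^6}$. The
number of tokens of $V^1$ is a Poisson variable with mean $o(n)$, so it
exceeds $n$ with probability at most $2^{-n}$. The value $c$ is determined
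by the inner products of $\sigma V^1$ with the basis from Proposition
\ref{adm}(2). Thus, moves with at most $n$ tokens give at most
$(2n2^{t^3}+1)^{t^2}\leq2^{2t^5}$ values of $c$. The total probability of
the rare values is therefore at most $2^{-n}+2^{2t^5-t^6}$. By (\ref{q}),
this is $o(\delta q)$.

By (\ref{gain}), there is a cell with a value $c$ that is not rare, in which
the event $y+\sigma V\in K$ has conditional probability at least
$1.8\,\delta$. We apply Proposition \ref{recenter} to the frame $(D',U')$,
the move $V^1$, this value $c$ and the point $y+\sigma V^0$ determined by
the cell. We obtain a point $y'\in x+\sigma\Nat^n$ with $f(y')=\beta$. Its
conditional probability, for the frame and the rate of the extended history,
is at least $0.9\cdot1.8\,\delta\geq1.6\,\delta$. \qed
\end{proof}

For $i=2t$, Proposition \ref{induction} gives a probability of at least
$1.28^t/4>1$. This contradiction completes the proof of Theorem \ref{main}.

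\section{Mca-programs and theories with weight atoms}\label{programs}

We recall the notions we need from \cite{mnt04}. An mca-clause has a
monotone cardinality atom $kX$ as its head. Its body lists such atoms, each
possibly preceded by $\n$. A set $M'$ is {\em one-step provable} from $M$ if
it satisfies the heads of all clauses whose bodies hold in $M$, and contains
only atoms that occur in those heads. A {\em supported model} is a set that
is one-step provable from itself.

The {\em reduct} $P^M$ is obtained by evaluating all literals with $\n$ in
$M$. Clauses with a false one are dropped, and the true ones are erased. The
set $M$ is a {\em stable model} of $P$ if it is the union of a chain
$\emptyset=M_0\subseteq M_1\subseteq\cdots$ in which each set is one-step
provable from the preceding one in $P^M$. Stable models are supported.

The completion of a program describes its supported models. To show that it
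does not help, we require a theory to be correct on supported models only.

\begin{definition}
A theory $\Gamma$, possibly with new atoms, {\em selects the stable models}
of a program $P$ if the following holds for every supported model $M$ of
$P$: the set $M$ is stable if and only if $M\cup M'$ is a model of $\Gamma$
for some set $M'$ of new atoms.
\end{definition}

In particular, a theory whose models are exactly the stable models of $P$
selects them.

We abbreviate $1\{a\}$ to $a$. Let $P_m$ consist of the following clauses,
where $1\leq i\leq m$ and $s\in\{0,1\}$:
\[
\begin{array}{l}
0\{a_i,b_i\}\lar\qquad\qquad r_{0,0}\lar\qquad\qquad r_{0,1}\lar r_{m,1}\\[3pt]
r_{i,s}\lar r_{i-1,s},\ \n(2\{a_i,b_i\})\\[3pt]
r_{i,s}\lar r_{i-1,1-s},\ 2\{a_i,b_i\}.
\end{array}
\]
Every clause has bounded length, and every atom occurs in at most two heads.
Thus, $O(m)$ ordinary propositional clauses, without new atoms, describe the
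supported models of $P_m$. For $I\subseteq\{a_1,b_1,\ldots,a_m,b_m\}$, let
$M_I$ consist of $I$ and all atoms $r_{i,s}$.

\begin{proposition}\label{prog}
Every set $M_I$ is a supported model of $P_m$. It is stable if and only if
$\IP_m(I)=1$.
\end{proposition}

\begin{proof}
The set $M_I$ satisfies every head, and every atom occurs in the head of a
clause whose body holds in $M_I$. So, $M_I$ is supported.

Let $s_i$ be the parity of the number of $j\leq i$ with $a_j,b_j\in I$.
Suppose that $s_m=1$. In the reduct we can derive $I\cup\{r_{0,0}\}$ in the
first step, and then the atoms $r_{i,s_i}$ one after another. The last of
them yields $r_{0,1}$, from which we derive all atoms $r_{i,1-s_i}$. Hence,
$M_I$ is stable. If $s_m=0$, then by induction every chain for the reduct
that is contained in $M_I$ stays within $I\cup\{r_{i,s_i}\colon0\leq i\leq
m\}$. Hence, $M_I$ is not stable. \qed
\end{proof}

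\begin{theorem}\label{asp}
Let $m$ be sufficiently large, and let $\Gamma$ select the stable models of
$P_m$. Then $\Gamma$ has size at least $2^{m^{1/400}}$ in each of the
following cases:
\begin{enumerate}
\item $\Gamma$ is a clausal theory without new atoms.
\item $\Gamma$ is a pseudo-Boolean theory with at most $m^{1/400}$ new
atoms.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $s$ be the size of $\Gamma$, and set all atoms $r_{i,0}$ and $r_{i,1}$
to true. By Proposition \ref{prog}, in case (1) we obtain an $\AOT$ circuit
for $\IP_m$ of size at most $s+1$. In case (2), we take the disjunction over
all assignments to the new atoms. It is an $\OAT$ circuit for $\IP_m$ of
size at most $1+2^{m^{1/400}}(s+1)$. In both cases, Corollary
\ref{circuits} gives the bound. \qed
\end{proof}

Cardinality atoms in the program are not essential, and the same phenomenon
occurs in the usual definition of reachability. Let $R_v$ be the program
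with the clauses
\[
0\{e_{ij}\}\lar\qquad\qquad r_1\lar\qquad\qquad r_j\lar r_i,\ e_{ij}
\qquad\qquad(1\leq i,j\leq v).
\]

\begin{corollary}
Theorem \ref{asp} holds with $P_m$ replaced by a normal program of size
$O(m)$. It also holds with $P_m$ replaced by $R_v$, for some $v=O(m)$.
\end{corollary}

\begin{proof}
For the first assertion, express the choice of each atom $a$ among the $a_i$
and $b_i$ by the clauses $a\lar\n(\bar a)$ and $\bar a\lar\n(a)$. Replace
$2\{a_i,b_i\}$ by $a_i,b_i$, and split each clause with
$\n(2\{a_i,b_i\})$ into two. Proposition \ref{prog} remains true if we add
to $M_I$ the atoms $\bar a$ with $a\notin I$. In the proof of Theorem
\ref{asp}, we then substitute $\neg a$ for $\bar a$.

For the second assertion, take a branching program for $\IP_m$ with
$v=O(m)$ nodes, no parallel edges, and source 1. Replace $e_{ij}$ by the
literal that labels the edge from $i$ to $j$, or by false if there is no
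such edge. If $i$ is the accepting node, replace $e_{ij}$ by true instead,
for all $j$, including $j=i$. Set all atoms $r_j$ to true. Every resulting
interpretation is a supported model of $R_v$. It is stable exactly when all
nodes are reachable from 1, that is, when $\IP_m=1$. The rest of the proof
is unchanged. \qed
\end{proof}

\section{Discussion}\label{disc}

Our results limit the approach to computing stable models that was proposed
in \cite{mnt04}. Cardinality and weight atoms can shorten a clausal theory
exponentially, but they cannot replace the loop formulas by a short list of
clauses, whatever the weights and however the clauses are found. A
translation of polynomial size into pseudo-Boolean constraints must
introduce polynomially many atoms. For $P_m$, linearly many new atoms
suffice, as they can record the parities $s_i$. The stable models of $P_m$
also have propositional formulas of polynomial size and unbounded depth.
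Thus, the conditional bound of \cite{lr06} does not apply to these programs.

Theorem \ref{main} does not refer to logic programs. In the language of
integer programming, it implies that the solutions of $\IP_m=1$ are not the
0/1 points of a union of $2^{m^{1/400}}$ polyhedra, each defined by
$2^{m^{1/400}}$ inequalities. We chose the parameters to make the estimates
easy to check, and we have not tried to optimize the exponents.

Several questions remain. The first concerns two-sided cardinality atoms
$kXl$. The negation of such an atom is a disjunction of two weight atoms,
and a clause with $j$ unnegated ones expands into $2^j$ clauses. So, the
proof of Theorem \ref{asp}(1) allows any number of negated two-sided atoms
in a clause, and up to $m^{1/400}$ unnegated ones. We do not know how to
remove this restriction.

The second question concerns deeper Boolean combinations of weight atoms,
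and clausal theories with new atoms. Our proof uses the fact that a single
violated inequality excludes about half of the moves around a vertex. A
violated disjunction of inequalities need not do so.

Finally, Theorem \ref{main} shows that a large set $K$ contains points with
both values of $f$. We do not know whether the two values must occur almost
equally often. A sufficiently strong statement of that kind would extend
Corollary \ref{circuits} to circuits with a majority gate at the top.

\begin{thebibliography}{99}

\bibitem{blm13}
S.~Boucheron, G.~Lugosi, and P.~Massart.
{\em Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{cas59}
J.W.S. Cassels.
{\em An Introduction to the Geometry of Numbers}. Springer, 1959.

\bibitem{dv04}
J.~Dunagan and S.~Vempala.
Optimal outlier removal in high-dimensional spaces.
{\em Journal of Computer and System Sciences}, 68, 2004.

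\bibitem{fag94}
F.~Fages.
Consistency of Clark's completion and existence of stable models.
{\em Methods of Logic in Computer Science}, 1, 1994.

\bibitem{hmpst93}
A.~Hajnal, W.~Maass, P.~Pudl\'ak, M.~Szegedy, and G.~Tur\'an.
Threshold circuits of bounded depth.
{\em Journal of Computer and System Sciences}, 46, 1993.

\bibitem{hal77}
G.~Hal\'asz.
Estimates for the concentration function of combinatorial number theory and
probability. {\em Periodica Mathematica Hungarica}, 8, 1977.

\bibitem{hp15}
K.A. Hansen and V.V. Podolskii.
Polynomial threshold functions and Boolean threshold circuits.
{\em Information and Computation}, 240, 2015.

\bibitem{has86}
J.~H{\aa}stad.
Almost optimal lower bounds for small depth circuits.
In {\em Proceedings of STOC}, 1986.

\bibitem{jan06}
T.~Janhunen.
Some (in)translatability results for normal logic programs and propositional
theories. {\em Journal of Applied Non-Classical Logics}, 16, 2006.

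\bibitem{jer75}
R.G. Jeroslow.
On defining sets of vertices of the hypercube by linear inequalities.
{\em Discrete Mathematics}, 11, 1975.

\bibitem{kw15}
V.~Kaibel and S.~Weltge.
Lower bounds on the sizes of integer programs without additional variables.
{\em Mathematical Programming}, 154, 2015.

\bibitem{kan14}
D.M. Kane.
The average sensitivity of an intersection of half spaces.
In {\em Proceedings of STOC}, 2014.

\bibitem{klp17}
G.~Kuperberg, S.~Lovett, and R.~Peled.
Probabilistic existence of regular combinatorial structures.
{\em Geometric and Functional Analysis}, 27, 2017.

\bibitem{lr06}
V.~Lifschitz and A.~Razborov.
Why are there so many loop formulas?
{\em ACM Transactions on Computational Logic}, 7, 2006.

\bibitem{lz04}
F.~Lin and Y.~Zhao.
ASSAT: computing answer sets of a logic program by SAT solvers.
{\em Artificial Intelligence}, 157, 2004.

\bibitem{lt06}
L.~Liu and M.~Truszczy\'nski.
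Properties and applications of programs with monotone and convex
constraints. {\em Journal of Artificial Intelligence Research}, 27, 2006.

\bibitem{mnt04}
V.W. Marek, I.~Niemel\"a, and M.~Truszczy\'nski.
Logic programs with monotone cardinality atoms.
In {\em Proceedings of LPNMR}, 2004. arXiv:cs/0310063.

\bibitem{mw18}
C.D. Murray and R.R. Williams.
Circuit lower bounds for nondeterministic quasi-polytime: an easy witness
lemma for NP and NQP. In {\em Proceedings of STOC}, 2018.

\bibitem{rot53}
K.F. Roth.
On certain sets of integers.
{\em Journal of the London Mathematical Society}, 28, 1953.

\bibitem{rv08}
M.~Rudelson and R.~Vershynin.
The Littlewood--Offord problem and invertibility of random matrices.
{\em Advances in Mathematics}, 218, 2008.

\bibitem{tom26}
T.S. Tomar.
Lower bounds for inner product and Kronecker powers: composite moduli,
threshold gates, and linear circuits of every depth. arXiv:2612.00720, 2026.

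\bibitem{wil18}
R.R. Williams.
New algorithms and lower bounds for circuits with linear threshold gates.
{\em Theory of Computing}, 14, 2018.

\end{thebibliography}

\end{document}
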